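\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\bf Carleman estimates and doubling inequalities for elliptic equations with periodic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Carleman estimate for elliptic operators with measurable periodic coefficients in which the large parameter is tied to the period, just as it is tied to the mesh size for finite differences. It shows that an initial doubling ratio $M$ stays below $M^C$ down to the optimal scale $C\log M$, which answers a question of Armstrong, Kuusi and Smart. Below that scale, in dimension $d\ge3$, we show that neither the doubling index nor the size of the nodal set is bounded by a power of $\log M$, even for uniformly smooth coefficients.
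\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

For $d\ge2$, let $A$ be a measurable $\Z^d$-periodic field of real symmetric matrices with $\Lambda^{-1}I\le A\le\Lambda I$. We study the weak solutions of
\begin{equation}\label{eq:main}
Lu:=-\dv(A\nabla u)=0 .
\end{equation}
Let $\bar A$ be the homogenized matrix, and set $r(x)=(x\cdot\bar A^{-1}x)^{1/2}$ and $E_\rho=\{r<\rho\}$. A number $\theta\in(0,1)$ is fixed throughout.

\begin{defi}
The doubling index of $u$ at scale $\rho$ is
\[
N_u(\rho)=\log\frac{\|u\|_{L^2(E_\rho)}}{\|u\|_{L^2(E_{\theta\rho})}} .
\]
\end{defi}

When $A$ is constant, $N_u$ is nondecreasing. This fact underlies quantitative unique continuation and the study of nodal sets. Our aim is to find out how much of it survives for periodic $A$. Given $N_u(R)\le N=\log M$, we look for bounds on $N_u(\rho)$, $\rho\le R$, that do not depend on $R$. After rescaling by $\varepsilon=1/R$, these are bounds for $-\dv(A(x/\varepsilon)\nabla\cdot)$ that are uniform in $\varepsilon$.

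\subsection{Setting and earlier work}

The known results fall into two groups, according to the scale.

\smallskip
\textbf{Large scales.} Here $A$ is only measurable. Approximate three-ball inequalities were proved by Kenig and Zhu \cite{KZ} and by Armstrong, Kuusi and Smart \cite{AKS1}. Kenig, Zhu and Zhuge \cite{KZZ} obtained doubling estimates down to the scale $M^\delta$, for any $\delta>0$. The best result we know of, and the closest to ours, is \cite{AKS2}: for a suitable $\theta$,
\begin{equation}\label{eq:AKS}
N_u(\rho)\le CN\log N\qquad\text{for } CN\le\rho\le R .
\end{equation}
As explained there, an example of Filonov \cite{Fil} shows that the minimal scale $CN$ cannot be lowered in general. The authors of \cite{AKS2} ask whether the factor $\log N=\log\log M$ is needed.

\smallskip
\textbf{Small scales.} Suppose that $A$ is also Lipschitz. Let $\mathcal D(N)$ be the supremum of $N_u(\rho)$ over all such $A$ with given ellipticity and Lipschitz constants, all $0<\rho\le R$, and all solutions in $E_R$ with $N_u(R)\le N$. Lin and Shen \cite{LS} proved that $\mathcal D(N)$ is finite, and they bounded the nodal sets uniformly. Explicit bounds were given in \cite{KZZ} and improved to $\mathcal D(N)\le e^{CN\log N}$ in \cite{AKS2}. In contrast, when the Lipschitz constant is bounded at the scale of the domain, the doubling index obeys a linear bound \cite{GL} and the nodal set a polynomial one \cite{Log}. The behavior of the doubling ratio below the scale $C\log M$ is singled out in \cite{AKS2} as perhaps the main remaining question. We know of no earlier result that rules out $\mathcal D(N)\le CN$.

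\smallskip
Our approach comes from numerical control theory. Gonz\'alez Casanova and Hern\'andez-Santamar\'ia \cite{GH}, following Boyer, Hubert and Le Rousseau \cite{BHL}, prove a Carleman estimate for a finite difference operator that has no exact unique continuation estimate uniform in the mesh. They keep the singular weight away from its singularity and tie the large parameter $\tau$ to the mesh size $h$, through a condition of the form $\tau h/(\delta T^2)\le\epsilon_0$. The weight then varies little over one cell, and the discrete corrections are dominated by the continuous commutator. For a discrete estimate with a radial weight, see \cite{FRRS}.

We use the same idea with the period in place of the mesh size. For a weight close to $r^{-\tau}$, the condition becomes $\tau/r\le\epsilon_0$. With $\tau$ of order $N$, this is exactly the optimal range of scales. An earlier Carleman-type inequality in homogenization is due to Zhang \cite{Zha}. It concerns solutions satisfying a growth condition and is proved by compactness.

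In what follows, $\|\cdot\|$ is the $L^2$ norm over the whole space, and $\|\cdot\|_E$ is the $L^2$ norm over $E$. Dot products and duality brackets are bilinear. The positive constants $C,c$ may change from line to line.

\subsection{Statement of the main results}

\subsubsection{Carleman estimate}

For $\tau\ge1$, define the weights
\begin{equation}\label{eq:weight}
\gamma=(\tau/r)^{1/12},\qquad \Phi=-\tau\log r+12\tau\gamma .
\end{equation}

\begin{theo}\label{thm:carleman}
There exist $C,\tau_0\ge1$ and $\epsilon_0\in(0,1/4)$, depending only on $d$ and $\Lambda$, such that the following holds for $\tau\ge\tau_0$. Let $u\in H^1(\R^d)$ and $f,F\in L^2(\R^d)$ be real, supported in a compact set $\mathcal C$, and satisfy $Lu=f+\dv F$.
\begin{enumerate}
\item[(i)] If $\tau/r\le\epsilon_0$ and $r\le\tau^3$ on $\mathcal C$, then
\[
\int\gamma e^{2\Phi}\big(\tau^3u^2+\tau r^2|\nabla u|^2\big)\le C\int e^{2\Phi}\big(r^4f^2+\tau^2r^2|F|^2\big).
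\]
\item[(ii)] If $\tau^2/r\le\epsilon_0$ on $\mathcal C$ and $\tau\in\Z+\frac{d+1}2$, then
\[
\int r^{-2\tau}\big(\tau^2u^2+r^2|\nabla u|^2\big)\le C\int r^{-2\tau}\big(r^4f^2+\tau^2r^2|F|^2\big).
\]
\end{enumerate}
\end{theo}

\begin{rmk}
Part (ii) is a perturbation of the estimate for the Laplacian, similar in spirit to the transfer principle of L\"u and Wang \cite{LW} for numerical schemes. Part (i) is the main point. In its range the homogenization error is too large to be absorbed as a source term, so it has to enter the commutator. The convexity $\gamma$ dominates this error, and it is summable over dyadic scales. This is why no logarithm is lost.
\end{rmk}

\subsubsection{Doubling results}

Our first application removes the logarithm from \eqref{eq:AKS}.

\begin{theo}\label{thm:doubling}
There is $C=C(d,\Lambda,\theta)$ such that, if $N\ge1$ and $u\in H^1(E_R)$ solves \eqref{eq:main} with $N_u(R)\le N$, then
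\[
N_u(\rho)\le CN\qquad\text{for all } CN\le\rho\le R .
\]
\end{theo}

In terms of $M=e^N$, the doubling ratio is at most $M^C$. It follows at once that
\[
\|u\|_{E_{\theta\rho}}\le M^C\|u\|_{E_{\theta^2\rho}}^{1/2}\|u\|_{E_\rho}^{1/2}\qquad\text{for } C\log M\le\theta\rho\le\theta R.
\]
Homogeneous harmonic polynomials show that the bound $CN$ is optimal up to the value of $C$.

\begin{cor}\label{cor:lip}
If $A$ is also Lipschitz, then $N_u(\rho)\le e^{CN}$ for all $0<\rho\le R$, where $C$ now also depends on the Lipschitz constant.
\end{cor}

The next result shows that a loss of exponential type does occur at small scales.

\begin{theo}\label{thm:example}
Let $d\ge3$. There are $c,\rho_*>0$ and a smooth, symmetric, uniformly elliptic, $\Z^d$-periodic field $A_\infty$ with the following property. For every large $N$ there are a smooth symmetric $\Z^d$-periodic field $A_N$, a radius $R$ comparable to $N^{1/3}$, and a real solution $u$ of $\dv(A_N\nabla u)=0$ in $E_R$ such that
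\[
N_u(R)\le N,\qquad N_u(\rho_*)\ge e^{cN^{1/3}},\qquad
\mathcal H^{d-1}\big(\{u=0\}\cap E_{\theta R}\big)\ge e^{cN^{1/3}}R^{d-1}.
\]
Moreover, $A_N\to A_\infty$ in $C^k$ for every $k$ as $N\to\infty$.
\end{theo}

Thus, for $d\ge3$ and sufficiently large fixed ellipticity and Lipschitz constants,
\[
e^{cN^{1/3}}\le\mathcal D(N)\le e^{CN}\qquad\text{for large } N.
\]
In particular, there is no polynomial bound for the doubling index or for the nodal set that is uniform in periodic homogenization. We do not determine the exponent between $1/3$ and $1$; see Section~\ref{sec:open}.

\subsection{Outline}

Section~\ref{sec:carleman} contains the proof of Theorem~\ref{thm:carleman}. In Section~\ref{sec:doubling} we deduce Theorem~\ref{thm:doubling} and Corollary~\ref{cor:lip}. Section~\ref{sec:example} is devoted to Theorem~\ref{thm:example}, and Section~\ref{sec:further} to further remarks. Auxiliary lemmas are proved in the appendices.

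\section{Carleman estimate for periodic operators}\label{sec:carleman}

We follow H\"ormander's scheme \cite[Chapter VIII]{Hor}: we first treat quadratic weights and then patch the local estimates together. Since $A$ cannot be differentiated, the commutator is computed on the Fourier side, with the help of Bloch waves (compare \cite{CV}).

\subsection{The change of variable and the effective symbol}

In Sections~\ref{sec:carleman} and \ref{sec:doubling} we replace $x$ by $\bar A^{-1/2}x$. Then $\bar A=I$, $r=|x|$, and $E_\rho$ is the ball $B_\rho$. The new field $A$ is periodic with respect to a lattice $\mathcal L$ with cell $Y$. Its ellipticity and the shape of $Y$ are controlled by $d$ and $\Lambda$.

For $h>0$, set $A_h=A(\cdot/h)$ and $L_h=-\dv(A_h\nabla\cdot)$. The next lemma, proved in Appendix~\ref{app:periodic}, provides a function $p$ that plays the role of the symbol of a consistent difference scheme with mesh size $h$.

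\begin{lem}\label{lem:bloch}
Let $\kappa\ge1$. There are $h_0,C>0$, depending on $d,\Lambda,\kappa$, such that for $h\le h_0$ there exist holomorphic maps $\omega\mapsto p(\omega)\in\mathbb C$ and $\omega\mapsto b_\omega\in H^1_{\rm loc}(\R^d)$ on $\{\omega\in\mathbb C^d:|\omega|<2\kappa+2\}$ with the following properties.
\begin{enumerate}
\item[(a)] $L_h(e^{-i\omega\cdot y}b_\omega)=p(\omega)e^{-i\omega\cdot y}$.
\item[(b)] The function $p(\omega)-\omega\cdot\omega$ and its derivatives of order one and two are bounded by $Ch$.
\item[(c)] Let $\zeta\in\R^d$, $|\zeta|\le1$, and write $\omega=\xi+i\zeta$. For compactly supported $g\in H^{-1}(\R^d)$, the functions
\[
Tg(\xi)=\langle g,e^{-i\xi\cdot y}b_\omega\rangle,\qquad T_jg(\xi)=\langle g,e^{-i\xi\cdot y}\partial_{\omega_j}b_\omega\rangle
\]
have $L^2(B_{2\kappa})$ norms at most $C\|g\|_{H^{-1}}$.
\end{enumerate}
\end{lem}

\subsection{An estimate for quadratic weights}

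\begin{lem}\label{lem:local}
There are $c_0,C>0$, depending only on $d$ and $\Lambda$, with the following property. Let $\zeta\in\R^d$ be a unit vector and $H$ a real symmetric matrix with $|H|\le\mu$. Let $\ell\ge1$ and $0<\sigma\le1$. Assume that
\begin{gather}
H\xi\cdot\xi+H\zeta\cdot\zeta\ge\sigma\quad\text{for all unit vectors }\xi\perp\zeta,\label{eq:convex}\\
h\le c_0,\qquad \mu\ell\le1,\qquad \mu h+\mu^2\ell+(\mu\ell)^4\le c_0\sigma.\label{eq:small}
\end{gather}
Set $q(y)=\zeta\cdot y+\frac12Hy\cdot y$. Then every real $v\in H^1(\R^d)$ supported in $\overline B_\ell$ satisfies
\[
\sigma\|v\|_{H^1}^2\le C\|g\|_{H^{-1}}^2,\qquad g:=e^qL_h(e^{-q}v).
\]
\end{lem}

\begin{proof}
Put $m(y)=Hy$ and $\nu=\mu\ell$. On $B_\ell$ we have $|m|\le\nu\le1$. For a test function $\psi$,
\begin{equation}\label{eq:form}
\langle g,\psi\rangle=\int A_h(\nabla-\zeta-m)v\cdot(\nabla+\zeta+m)\psi .
\end{equation}

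\textbf{Step 1. Reduction to bounded frequencies.} Taking $\psi=v$ gives
\[
\|v\|_{H^1}\le C(\|v\|+\|g\|_{H^{-1}}).
\]
If $\|g\|_{H^{-1}}\ge\|v\|$, we are done. Otherwise $\|v\|_{H^1}\le C_1\|v\|$, with $C_1=C_1(d,\Lambda)\geq1$. Set $\kappa=2C_1$ and fix $\chi\in C_c^\infty(B_{2\kappa})$ with $\chi=1$ on $B_\kappa$. Let $\hat v(\xi)=\int e^{-i\xi\cdot y}v$ and $w=\chi\hat v$. By Plancherel's theorem,
\begin{equation}\label{eq:w}
c\|v\|\le\|w\|\le C\|v\|,\qquad \|\nabla w\|\le C\ell\|v\| .
\end{equation}
It remains to prove that $\sigma\|v\|^2\le C\|g\|_{H^{-1}}^2$.

\smallskip
\textbf{Step 2. The equation for $w$.} Let $L^\zeta=e^{\zeta\cdot y}L_he^{-\zeta\cdot y}$ and $v_j=m_jv$. We expand \eqref{eq:form} in $m$ and use $m_j\nabla v=\nabla v_j-vHe_j$. This gives
\begin{equation}\label{eq:expand}
g=L^\zeta v+\sum_j(\partial_{\zeta_j}L^\zeta)v_j-\big(\tr(A_hH)+A_hm\cdot m\big)v .
\end{equation}
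In particular, $\|L^\zeta v\|_{H^{-1}}\le\|g\|_{H^{-1}}+C\nu\|v\|$. On the support of $v$, we may replace $m_j$ by its truncation at the levels $\pm\nu$, whose gradient is at most $\mu$. Commuting this function with $L^\zeta$, we find
\begin{equation}\label{eq:vj}
\|L^\zeta v_j\|_{H^{-1}}\le C\nu\|L^\zeta v\|_{H^{-1}}+C\mu\|v\|\le C\mathcal E,\qquad
\mathcal E:=\|g\|_{H^{-1}}+(\mu+\nu^2)\|v\| .
\end{equation}

By Lemma~\ref{lem:bloch}(a) and the symmetry of $A$, every compactly supported $V\in H^1$ satisfies
\[
T(L^\zeta V)=p\hat V,
\]
where $p$ and its derivatives are evaluated at $\omega=\xi+i\zeta$. Differentiating with respect to $\zeta_j$ yields
\[
T\big((\partial_{\zeta_j}L^\zeta)V\big)=i(\partial_jp)\hat V-iT_j(L^\zeta V).
\]
We now apply $T$ to \eqref{eq:expand} and note that $\hat v_j=i(H\nabla\hat v)_j$. Set
\[
Q=p-\beta\cdot\nabla_\xi,\qquad \beta=H\nabla p .
\]
Lemma~\ref{lem:bloch}(c) and \eqref{eq:vj} give $\|Q\hat v\|_{B_{2\kappa}}\le C\mathcal E$. As $\beta$ and its first derivatives are $O(\mu)$, it follows that
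\begin{equation}\label{eq:Qw}
\|Qw\|\le C\mathcal E,\qquad \|pw\|\le\|Qw\|+C\mu\ell\|v\| .
\end{equation}

\textbf{Step 3. The commutator.} Let $\tilde Q=\bar p+\bar\beta\cdot\nabla_\xi$. Expanding the squares, we get
\[
\|Qw\|^2-\|\tilde Qw\|^2=-2\int\re(\bar p\beta)\cdot\nabla|w|^2+\sum_{j,k}\int(\beta_j\bar\beta_k-\bar\beta_j\beta_k)\,\partial_jw\,\partial_k\bar w .
\]
We integrate by parts in both terms. The matrix in the last one is antisymmetric, so no second derivative of $w$ appears, and this term is $O(\mu^2\|\nabla w\|\|w\|)$. Therefore
\begin{equation}\label{eq:comm}
\|Qw\|^2\ge2\int\big(H\nabla p\cdot\overline{\nabla p}-C\mu|p|\big)|w|^2-C\mu^2\ell\|v\|^2 .
\end{equation}

By Lemma~\ref{lem:bloch}(b),
\[
H\nabla p\cdot\overline{\nabla p}=4(H\xi\cdot\xi+H\zeta\cdot\zeta)+O(\mu h).
\]
Since $\omega\cdot\omega=|\xi|^2-1+2i\xi\cdot\zeta$, each $\xi\in B_{2\kappa}$ lies within $C|\omega\cdot\omega|\le C(|p|+h)$ of a unit vector orthogonal to $\zeta$. So \eqref{eq:convex} implies
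\[
H\nabla p\cdot\overline{\nabla p}\ge4\sigma-C\mu(|p|+h).
\]
By \eqref{eq:Qw}, we also have
\[
\mu\int|p||w|^2\le\mu\|w\|\|pw\|\le\|Qw\|^2+C\mu^2\ell\|v\|^2.
\]
Inserting these bounds in \eqref{eq:comm} and using \eqref{eq:w} and \eqref{eq:Qw}, we obtain
\[
\sigma\|v\|^2\le C\|g\|_{H^{-1}}^2+C(\mu h+\mu^2\ell+\nu^4)\|v\|^2 .
\]
By \eqref{eq:small}, the last term is absorbed when $c_0$ is small.
\end{proof}

\subsection{Patching the local estimates: proof of Theorem~\ref{thm:carleman}(i)}

As a function of $r$, the weight \eqref{eq:weight} satisfies
\begin{equation}\label{eq:Phi}
\Phi'=-\frac\tau r(1+\gamma),\qquad \Phi''+\frac{\Phi'}r=\frac{\tau\gamma}{12r^2}.
\end{equation}
For $r\ge\tau$, we also have $|\nabla^k\Phi|\le C\tau r^{-k}$, $k=2,3$.

For $z\ne0$, let $\varrho_z=\frac12\tau^{-2/5}|z|$, and suppose that $B_{\varrho_z}(z)$ meets $\mathcal C$. On this ball, $r$ and $\gamma$ are comparable to their values at $z$, and $c\tau^{-1/6}\le\gamma\le(3\epsilon_0)^{1/12}<1$. We set
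\[
h=|\nabla\Phi(z)|\in\big[\tau/|z|,\,2\tau/|z|\big],\qquad y=h(x-z).
\]
In the variable $y$, the operator $L$ is $h^2L_h$ for a translate of $A$. The ball is contained in $B_\ell$, with $\ell=\tau^{3/5}$. On it, $\Phi-\Phi(z)$ differs by at most $C\tau\cdot\tau^{-6/5}\le C$ from the polynomial $q$ associated with
\[
\zeta=h^{-1}\nabla\Phi(z),\qquad H=h^{-2}\nabla^2\Phi(z).
\]

We may take $\mu=C/\tau$. By \eqref{eq:Phi}, condition \eqref{eq:convex} holds with $\sigma=\gamma(z)/(48\tau)\ge c\tau^{-7/6}$. Moreover,
\[
h\le2\gamma(z)^{12},\qquad \mu h\le C\gamma(z)^{11}\sigma,\qquad \mu^2\ell+(\mu\ell)^4\le C\tau^{-7/5}.
\]
Hence \eqref{eq:small} holds if $\epsilon_0$ is small and $\tau_0$ is large.

Let $\chi_z$ be a cutoff supported in $B_{\varrho_z}(z)$ and equal to $1$ on $B_{\varrho_z/2}(z)$, with $0\le\chi_z\le1$ and $|\nabla\chi_z|\le C\tau^{2/5}/r$. Then $L(\chi_zu)=f_z+\dv F_z$, where
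\begin{equation}\label{eq:cutoff}
f_z=\chi_zf-\nabla\chi_z\cdot(F+A\nabla u),\qquad F_z=\chi_zF-uA\nabla\chi_z .
\end{equation}
We apply Lemma~\ref{lem:local} to $v=e^q\chi_zu$ and go back to the variable $x$. This gives
\[
\sigma\int e^{2\Phi}\big(|\chi_zu|^2+h^{-2}|\nabla(\chi_zu)|^2\big)\le C\int e^{2\Phi}\big(h^{-4}f_z^2+h^{-2}|F_z|^2\big).
\]
Write $e(u)=e^{2\Phi}(\tau^3u^2+\tau r^2|\nabla u|^2)$. Multiplying by $\tau^4$ and using \eqref{eq:cutoff}, we get
\[
\int_{B_{\varrho_z/2}(z)}\gamma\,e(u)\le C\int_{B_{\varrho_z}(z)}\Big(e^{2\Phi}\big(r^4f^2+\tau^2r^2|F|^2\big)+\tau^{-1/5}e(u)\Big).
\]

This inequality is trivial when the ball does not meet $\mathcal C$. We integrate it over $z\neq0$ against $\varrho_z^{-d}\,dz$. For each $x\neq0$, the sets $\{z:|x-z|<\varrho_z/2\}$ and $\{z:|x-z|<\varrho_z\}$ have measure comparable to $1$. We thus obtain (i) with the additional term $C\tau^{-1/5}\int e(u)$ on the right. On $\mathcal C$ we have $\tau^{-1/5}\le\tau^{-1/30}\gamma$, so this term is absorbed for large $\tau_0$. \qed

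\subsection{Far from the origin: proof of Theorem~\ref{thm:carleman}(ii)}\label{sec:far}

Let $\phi_j$ and $\Psi_j$ be the periodic correctors and flux correctors. Thus $\Psi_j$ is an antisymmetric matrix field, and
\[
A(e_j+\nabla\phi_j)=e_j+\dv\Psi_j .
\]
Both are bounded by a constant $C(d,\Lambda)$; see Appendix~\ref{app:periodic}. Testing the equation $\dv A(e_j+\nabla\phi_j)=0$ with $\phi_j\psi^2$ gives
\begin{equation}\label{eq:mult}
\|\psi\nabla\phi_j\|\le C\big(\|\psi\|+\|\phi_j\nabla\psi\|\big).
\end{equation}

Set $\mathcal N=\|r^{-\tau}u\|$ and $\mathcal R=\tau^{-1}\|r^{2-\tau}f\|+\|r^{1-\tau}F\|$. Testing the equation for $u$ with $r^{2-2\tau}u$, we find
\begin{equation}\label{eq:cacc}
\|r^{1-\tau}\nabla u\|\le C(\tau\mathcal N+\mathcal R).
\end{equation}
It therefore suffices to show that $\mathcal N\le C\mathcal R$.

By Lemma~\ref{lem:laplace}, the equation $-\Delta z=r^{-2\tau}u$ has a solution in $\R^d\setminus\{0\}$ with
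\[
\tau\|r^{\tau-2}z\|+\|r^{\tau-1}\nabla z\|+\tau^{-1}\|r^\tau\nabla^2z\|\le C\mathcal N .
\]
Let $Z=z+\sum_j\phi_j\partial_jz$. We use \eqref{eq:mult} with $\psi$ equal to $r^{\tau-1}\partial_jz$ times a cutoff that vanishes for $r\le\tau^2/(2\epsilon_0)$ and equals $1$ for $r\ge\tau^2/\epsilon_0$. This yields
\[
\tau\|r^{\tau-2}Z\|_{\mathcal C}+\|r^{\tau-1}\nabla Z\|_{\mathcal C}\le C\mathcal N .
\]
Consequently,
\[
\Big|\int A\nabla Z\cdot\nabla u\Big|=\Big|\int(fZ-F\cdot\nabla Z)\Big|\le C\mathcal N\mathcal R .
\]

On the other hand,
\[
A\nabla Z=\nabla z+\sum_j\big((\dv\Psi_j)\partial_jz+\phi_jA\nabla\partial_jz\big),
\qquad \int\nabla z\cdot\nabla u=\mathcal N^2.
\]
We integrate by parts in the term containing $\Psi_j$ and use its antisymmetry. Together with \eqref{eq:cacc}, this gives
\begin{align*}
\mathcal N^2&\le C\mathcal N\mathcal R+C\int\sum_j(|\phi_j|+|\Psi_j|)\,|\nabla^2z|\,|\nabla u|\\
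&\le C\mathcal N\mathcal R+C\,\tau\mathcal N\cdot\epsilon_0\tau^{-2}\cdot(\tau\mathcal N+\mathcal R).
\end{align*}
For small $\epsilon_0$, we conclude that $\mathcal N\le C\mathcal R$. \qed

\section{Doubling inequalities}\label{sec:doubling}

\subsection{From the Carleman estimate to doubling}

The following argument is classical; see \cite{DF,Bak}.

\begin{lem}\label{lem:doubling}
There is $C_0=C_0(d,\Lambda,\theta)\ge\tau_0$ with the following property. Let $u\in H^1(B_R)$ solve \eqref{eq:main}, with $N_u(R)\le N$ and $N\ge1$. Let $0<\rho\le R$ and $\tau\ge C_0N$. If $\tau$ and $\mathcal C=\{\theta\rho/4\le r\le R\}$ satisfy the hypotheses of (i) or (ii) in Theorem~\ref{thm:carleman}, then $N_u(\rho)\le C_0\tau$.
\end{lem}

\begin{proof}
In case (ii), let $\Phi$ stand for $-\tau\log r$. In both cases $\tau\le-r\Phi'\le2\tau$ on $\mathcal C$. In case (i) we have $\gamma\tau\ge1$ there. So, in both cases,
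\[
\|e^\Phi U\|\le C\big(\|e^\Phi r^2f\|+\|e^\Phi rF\|\big)
\]
whenever $LU=f+\dv F$ with $U,f,F$ supported in $\mathcal C$.

Set $R'=\theta^{2/3}R$. We take $U=\chi u$, where the cutoff $\chi$ equals $1$ for $\theta\rho/2\le r\le R'$, is supported in $\{\theta\rho/4\le r\le\theta^{1/3}R\}$, and satisfies $r|\nabla\chi|\le C$. We compute $LU$ as in \eqref{eq:cutoff} and use Caccioppoli's inequality. Since $\Phi$ is decreasing, we get, for $\theta\rho/2\le s\le R'$,
\begin{equation}\label{eq:three}
e^{\Phi(s)}\|u\|_{B_s}\le Ce^{\Phi(\theta\rho/4)}\|u\|_{B_{\theta\rho}}+Ce^{\Phi(R')}\|u\|_{B_R}.
\end{equation}

For $s=\theta R$, the left-hand side is at least $\theta^{-\tau/3}e^{-N}e^{\Phi(R')}\|u\|_{B_R}$. If $C_0$ is large, it follows that
\[
e^{\Phi(R')}\|u\|_{B_R}\le Ce^{\Phi(\theta\rho/4)}\|u\|_{B_{\theta\rho}} .
\]
We use this inequality directly if $\rho>R'$, and we combine it with \eqref{eq:three} for $s=\rho$ otherwise. In both cases,
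\[
\|u\|_{B_\rho}\le Ce^{\Phi(\theta\rho/4)-\Phi(\rho)}\|u\|_{B_{\theta\rho}}\le C(4/\theta)^{2\tau}\|u\|_{B_{\theta\rho}} .\qedhere
\]
\end{proof}

\subsection{The measurable case: proof of Theorem~\ref{thm:doubling}}

Choose $\tau_1\in\Z+\frac{d+1}2$ in $[C_0N,C_0N+1]$ and put
\[
\rho_1=\frac{4\tau_1^2}{\theta\epsilon_0},\qquad R_1=\min(R,\rho_1).
\]
Lemma~\ref{lem:doubling}, in case (ii), gives $N_u(\rho)\le C_0\tau_1$ for $\rho\in[R_1,R]$. If $R_1=R$, this is just the hypothesis.

Next let $\tau_2=\max\{C_0^2,4/(\theta\epsilon_0)\}\,\tau_1$, so that $R_1\le\tau_2^3$. We apply Lemma~\ref{lem:doubling} again, in case (i), with $R_1$ and $C_0\tau_1$ in place of $R$ and $N$. It gives $N_u(\rho)\le C_0\tau_2$ for $4\tau_2/(\theta\epsilon_0)\le\rho\le R_1$. Since $\tau_2\le CN$, the theorem follows. \qed

\subsection{The Lipschitz case: proof of Corollary~\ref{cor:lip}}

We use the classical inequalities for Lipschitz coefficients \cite{GL,ARRV}. There are $\lambda\ge4$, $\alpha\in(0,1)$ and $C$ such that, for $0<s\le\varrho\le1$ and every nonzero solution in a ball $B_{\lambda\varrho}$ with arbitrary center,
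\[
\|u\|_{B_{2\varrho}}\le C\|u\|_{B_\varrho}^\alpha\|u\|_{B_{\lambda\varrho}}^{1-\alpha},\qquad
\frac{\|u\|_{B_{2s}}}{\|u\|_{B_s}}\le C\bigg(\frac{\|u\|_{B_{\lambda\varrho}}}{\|u\|_{B_\varrho}}\bigg)^{C}.
\]

By Theorem~\ref{thm:doubling}, we have $N_u\le CN$ on $[R_0,R]$, where $R_0=\min(R,CN)$. Normalize $\|u\|_{B_{R_0}}=1$ and set $\varrho=(1-\theta)\lambda^{-1}\min(1,R_0)$. We can cover $B_{\theta R_0}$ by $CN^d$ balls of radius $\varrho$ centered in it. On one of them, the norm of $u$ is at least $e^{-CN}$.

Join the center of this ball to the origin by at most $CN$ steps of length at most $\varrho$, and apply the three-ball inequality at each step. This gives
\[
\|u\|_{B_\varrho}\ge\exp(-CN\alpha^{-CN})\ge\exp(-e^{CN}).
\]
Together with the second inequality above, it bounds $N_u(\rho)$ by $e^{CN}$ for all $\rho\le R_0$. \qed

\section{Growth of the doubling index at small scales}\label{sec:example}

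We build a solution that switches to a new Fourier mode at every half-period, with a frequency that grows geometrically. Switching between modes goes back to Pli\'s \cite{Pli} and Miller \cite{Mil}. Krymskii, Logunov and Pagano \cite{KLP} used it to obtain doubly exponential decay for non-periodic coefficients.

Periodicity creates a new difficulty: the perturbation that performs one switch acts on the solution in all the other cells too. We overcome it by solving a moment problem for all the cells at once, using a biorthogonal family in the spirit of Fattorini and Russell \cite{FR}.

We take $d=3$; for $d>3$ one adds dummy variables. Points are written $(x,t)\in\T^2\times\R$, with $\T=\R/2\pi\Z$, and in this section $\dv$ and $\nabla$ act on $x$ only. We look for
\[
A=\diag\big(B_0(t)+\Gamma(x,t),\,1\big),
\]
with period $2$ in $t$. A diagonal change of variables makes such a field $\Z^3$-periodic and preserves the doubling indices.

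\subsection{An approximate solution}

Fix a smooth $1$-periodic function $b$ with $1\le b\le400$, $b=1$ on $[-\frac18,\frac18]$, and $\int_0^1b\ge200$. On $[j,j+1]$, set $B_0=\diag(b,1)$ if $j$ is even and $B_0=\diag(1,b)$ if $j$ is odd. Let $L_0=-\partial_t^2-\dv B_0\nabla$.

For $\xi\in\Z^2\setminus\{0\}$, put $q_\xi=B_0\xi\cdot\xi$. The flow of the Riccati equation $a'=q_\xi-a^2$ preserves $[|\xi|,20|\xi|]$, so there is a periodic solution in this interval. Arguing likewise in reversed time, we find positive solutions $\varphi_\xi^\pm$ of $\varphi''=q_\xi\varphi$. Normalizing their Wronskian to be $1$, we have
\begin{equation}\label{eq:phi}
|\xi|\le\pm\frac{(\varphi_\xi^\pm)'}{\varphi_\xi^\pm}\le20|\xi|,\qquad
\frac1{40|\xi|}\le\varphi_\xi^+\varphi_\xi^-\le\frac1{2|\xi|}.
\end{equation}

\textbf{The frequencies.} Let $J$ be a large integer. Set $J_0=\lfloor\theta J/2\rfloor$, $P=C_*J^2$ and $\delta=e^{-P/4}$, where $C_*\ge1$ will be fixed later. For $|j|\le J$, choose integers
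\[
n_j\equiv1\pmod 3,\qquad X_j\le n_j\le\tfrac32X_j,\qquad X_j=P\,2^{\max(j+J_0,\,0)},
\]
in such a way that the numbers $n_j^2+1$ have pairwise distinct square-free parts.

This can be done inductively. If $n<n'\le\frac32n$, then
\[
(n^2+1)(n'^2+1)=(nn'+1)^2+(n'-n)^2
\]
lies strictly between two consecutive squares. Each earlier choice therefore excludes at most one candidate, and there are more than $2J$ candidates.

Let $k_j=(n_j,1)$ for even $j$, and $k_j=(1,n_j)$ for odd $j$. These vectors belong to $\Xi=(1,1)+3\Z^2$. Note that $\Xi\cap(-\Xi)=\emptyset$. We also set
\[
K=100\max_j|k_j|,\qquad S_j=[j,j+1/K].
\]
For large $J$ we have $J\le K\le e^{2J}$. By \eqref{eq:phi}, if $|\xi|\le K$ then $\varphi^\pm_\xi$ varies by a bounded factor on each $S_j$.

\smallskip
\textbf{The amplitudes.} Let $y_j$ be the positive multiple of $\varphi^-_{k_j}$ determined by
\[
y_{-J}(-J)=1,\qquad y_{j+1}(j)=\delta\,y_j(j),
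\]
and set $W_j=y_j(j)$.

\begin{lem}\label{lem:amp}
For large $J$, we have
\begin{gather}
e^{-3n_{j+1}}\le W_{j+1}/W_j\le e^{-n_{j+1}},\qquad y_j(j+1)\le\delta W_{j+1},\label{eq:W}\\
y_j(t)=W_je^{-|k_j|(t-j)}\big(1+O(\delta^{1/2})\big)\qquad\text{for }0\le t-j\le\tfrac1{16}.\label{eq:pure}
\end{gather}
\end{lem}

\begin{proof}
The rate $a_l=-y_l'/y_l\in[|k_l|,20|k_l|]$ solves $a_l'=a_l^2-q_{k_l}$. Hence $|\int(a_l^2-q_{k_l})|\le20|k_l|$, where the integrals in this proof are over $[j,j+1]$. On this interval $q_{k_j}=bn_j^2+1$ and $q_{k_{j+1}}=b+n_{j+1}^2$. It follows that
\[
\int a_j\ge\frac1{20|k_j|}\int a_j^2\ge9n_j,\qquad
n_{j+1}\le\int a_{j+1}\le\Big(\int a_{j+1}^2\Big)^{1/2}\le2n_{j+1}\le6n_j .
\]
As $W_{j+1}=\delta W_je^{-\int a_{j+1}}$ and $y_j(j+1)=W_je^{-\int a_j}$, we get \eqref{eq:W}.

For $|t-j|\le\frac18$, write $y_j=\alpha e^{-|k_j|(t-j)}+\alpha'e^{|k_j|(t-j)}$. At $t=j+\frac18$ we have $y_j>0$ and $y_j'<0$. This forces $|\alpha'|\le e^{-|k_j|/4}\alpha$, and \eqref{eq:pure} follows.
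\end{proof}

Let $\chi_j(t)$ rise from $0$ to $1$ inside $S_{j-1}$, fall back to $0$ inside $S_{j+1}$, and be constant elsewhere, with $|\chi_j'|\le CK$ and $|\chi_j''|\le CK^2$. We omit the rise for $j=-J$ and the fall for $j=J$. Define
\[
u^0=\sum_{|j|\le J}\chi_j(t)\,y_j(t)\,e^{ik_j\cdot x},\qquad
u^\flat=W_je^{ik_j\cdot x-|k_j|(t-j)}\ \text{ on }\T^2\times S_j .
\]
Put $S=\bigcup_{|j|\le J}S_j$. For $w=\sum_{\xi\in\Xi}w_\xi(t)e^{i\xi\cdot x}$, consider the norms
\[
\|w\|_\pm=\max_{|j|\le J}W_j^{-1}\Big(K\int_{S_j}\sum_{\xi\in\Xi}|\xi|^{\pm2}|w_\xi(t)|^2\,dt\Big)^{1/2}.
\]
Let $\mathcal X$ be the Banach space of such series that vanish for $t\notin S$ and have finite norm $\|\cdot\|_-$. By Lemma~\ref{lem:amp}, $L_0u^0\in\mathcal X$ and
\begin{equation}\label{eq:err}
\|L_0u^0\|_-\le CK^2\delta,\qquad \|u^0-u^\flat\|_+\le CK\delta^{1/2}.
\end{equation}

\subsection{The linearized problem}

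Let $\mathcal K$ be either $\{\pm k_j:j\text{ even}\}$ or $\{\pm k_j:j\text{ odd}\}$. The following lemma is proved in Appendix~\ref{app:moment}.

\begin{lem}\label{lem:moment}
Let $k\in\mathcal K$ and $\eta\in3\Z^2$, with $0<|\eta|\le2K$. There is a smooth function $\Gamma_{k,\eta}$, compactly supported in $(0,1/K)$ and with values in the real symmetric $2\times2$ matrices, such that $\|\Gamma_{k,\eta}\|_{C^J}\le K^{CJ}$ and, for all $k'\in\mathcal K$,
\[
\int e^{(|k'+\eta|-|k'|)t}\,\Gamma_{k,\eta}(t)k'\cdot(k'+\eta)\,dt=\delta_{kk'},\qquad
\int e^{-(|k'+\eta|+|k'|)t}\,\Gamma_{k,\eta}(t)\,dt=0 .
\]
Here $\delta_{kk'}$ is the Kronecker symbol, and $C$ does not depend on $J$ or $C_*$.
\end{lem}

We call $\Gamma(x,t)$ \emph{admissible} if it is smooth, real symmetric and $2$-periodic in $t$, its frequencies in $x$ lie in $3\Z^2$, and it is supported in the interior of $\T^2\times\bigcup_{j\in\Z}S_j$.

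\begin{prop}\label{prop:linear}
There are $C_1\geq1$, independent of $J$ and $C_*$, and a real-linear map $f\mapsto(\Gamma,w)$ on $\mathcal X$, such that $\Gamma$ is admissible, $w\in H^1(\T^2\times\R)$, and
\[
L_0w=f+\mathbf 1_S\dv(\Gamma\nabla u^\flat).
\]
With $D=K^{C_1J}$, we have
\begin{gather}
\|\Gamma\|_{C^J}+\|w\|_+\le D\|f\|_-,\label{eq:lin}\\
\|w(\cdot,t)\|_{\T^2}\le D\|f\|_-\big(y_0(t)+W_1\big)\qquad\text{for }1/K\le t\le1.\label{eq:pointwise}
\end{gather}
\end{prop}

\begin{proof}
Let $g=f+\mathbf 1_S\dv(\Gamma\nabla u^\flat)$, where $\Gamma=\sum_\eta\Gamma_\eta(t)e^{i\eta\cdot x}$ is still to be chosen. On $S_j$,
\begin{equation}\label{eq:g}
g_\xi=f_\xi-W_je^{-|k_j|(t-j)}\,\Gamma_{\xi-k_j}(t)k_j\cdot\xi .
\end{equation}
We take for $w$ the $H^1$ solution of $L_0w=g$, namely
\begin{equation}\label{eq:green}
w_\xi(t)=\varphi_\xi^-(t)\int_{-\infty}^t\varphi_\xi^+g_\xi+\varphi_\xi^+(t)\int_t^\infty\varphi_\xi^-g_\xi .
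\end{equation}
By \eqref{eq:phi}, the kernel of this formula is at most $e^{-|\xi||t-t'|}/(2|\xi|)$. We shall use the Cauchy--Schwarz bound
\begin{equation}\label{eq:L1}
\sum_\xi|\xi|^{-2}\Big(\int_{S_l}|g_\xi|\Big)^2\le K^{-2}W_l^2\|g\|_-^2,
\end{equation}
which also holds for $f$.

\smallskip
\textbf{Step 1. Choice of $\Gamma$.} The only dangerous contributions to \eqref{eq:green} are the slowly decaying modes created at earlier times. Set $I_j(\xi)=\int_{S_j}\varphi_\xi^+g_\xi$. We shall ensure that
\begin{equation}\label{eq:cond}
\sum_{l=-J}^jI_l(\xi)=0\qquad\text{for }|j|\le J,\quad\xi\in\Xi,\quad|\xi|\le K,\quad\xi\ne k_j .
\end{equation}
For $m\in\Z$ and $t\in S_m$, put
\[
\Gamma(x,t)=\sum_{\substack{|l|\le J\\ l\equiv m\ (\mathrm{mod}\ 2)}}\ \sum_{\substack{\xi\in\Xi,\ |\xi|\le K\\ \xi\ne k_l}}
2\re\big(c_{l,\xi}e^{i(\xi-k_l)\cdot x}\big)\,\Gamma_{k_l,\xi-k_l}(t-m),
\]
and let $\Gamma=0$ elsewhere. This field is admissible and $\Gamma_0=0$. In particular, $I_j(k_j)=\int_{S_j}\varphi_{k_j}^+f_{k_j}$.

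On $S_j$ we have $B_0=I$, so
\[
\varphi_\xi^+=\alpha_{j,\xi}e^{|\xi|(t-j)}+\alpha'_{j,\xi}e^{-|\xi|(t-j)},
\]
and $\alpha_{j,\xi}\ge\varphi_\xi^+(j)$ by \eqref{eq:phi}. We insert this and \eqref{eq:g} in $I_j(\xi)$ and apply Lemma~\ref{lem:moment}. We use it with $k'=k_j$ for the terms containing $c_{l,\cdot}$, and with $k'=-k_j$ for the conjugate terms, which therefore do not contribute. For $\xi$ as in \eqref{eq:cond}, we obtain
\[
I_j(\xi)=\int_{S_j}\varphi_\xi^+f_\xi-\alpha_{j,\xi}W_jc_{j,\xi}.
\]
The $k_j$ are distinct, so \eqref{eq:cond} holds with the choice
\[
c_{j,\xi}=\frac1{\alpha_{j,\xi}W_j}\Big(\int_{S_j}\varphi_\xi^+f_\xi+\mathbf 1_{\{\xi=k_{j-1}\}}\int_{S_{j-1}}\varphi_\xi^+f_\xi\Big),
\]
where the last term is omitted for $j=-J$. For $\xi=k_{j-1}$, \eqref{eq:phi} and \eqref{eq:W} give
\[
\frac{\varphi_\xi^+(j-1)W_{j-1}}{\varphi_\xi^+(j)W_j}\le20\,\frac{y_{j-1}(j)}{W_j}\le20 .
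\]
By \eqref{eq:L1}, it follows that $|c_{j,\xi}|\le C\|f\|_-$. Hence $\|\Gamma\|_{C^J}+\|g\|_-\le K^{CJ}\|f\|_-$.

\smallskip
\textbf{Step 2. The frequencies $|\xi|\le K$.} Let $t\in S_j$. By \eqref{eq:L1}, the intervals $S_l$ with $l\ge j$ contribute at most
\[
\sum_{l\ge j}W_l\|g\|_-\le CW_j\|g\|_-
\]
to $|w_\xi(t)|$. By \eqref{eq:cond}, the total contribution of the earlier intervals vanishes unless $\xi=k_{j-1}$. In that case it is
\[
|\varphi_\xi^-(t)I_{j-1}(\xi)|\le Cy_{j-1}(t)\|g\|_-\le CW_j\|g\|_- .
\]
For $1/K\le t\le1$, the same argument gives $|w_\xi(t)|\le C(y_0(t)+W_1)\|g\|_-$. Summing over these frequencies costs only a fixed power of $K$.

\smallskip
\textbf{Step 3. The frequencies $|\xi|>K$.} By Young's inequality, \eqref{eq:green} maps $L^2(S_l)$ to $L^2(S_j)$ with norm at most $C|\xi|^{-2}e^{-K|j-l|/4}$. By \eqref{eq:W}, we have $W_l\le e^{K|j-l|/8}W_j$. These frequencies therefore contribute at most $C\|g\|_-$ to $\|w\|_+$.

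For $1/K\le t\le1$, \eqref{eq:L1} bounds their contribution to $\|w(\cdot,t)\|_{\T^2}$ by
\[
C\sum_le^{-K\operatorname{dist}(t,S_l)}W_l\|g\|_-\le C\big(W_0e^{-Kt}+W_1\big)\|g\|_- .
\]
Since $W_0e^{-Kt}\le y_0(t)$, this proves \eqref{eq:lin} and \eqref{eq:pointwise}.
\end{proof}

\subsection{The nonlinear problem: proof of Theorem~\ref{thm:example}}

\textbf{Step 1. An exact solution.} Fix $C_*=200C_1$. Then $K\le D\le e^{2C_1J^2}=\delta^{-1/25}$. With $(\Gamma,w)$ given by Proposition~\ref{prop:linear}, consider the map on $\mathcal X$
\[
f\longmapsto-L_0u^0+\mathbf 1_S\dv\big(\Gamma\nabla(u^0-u^\flat+w)\big).
\]
We have $\|\dv(\Gamma\nabla v)\|_-\le C\|\Gamma\|_{L^\infty}\|v\|_+$. By \eqref{eq:err} and \eqref{eq:lin}, on the ball $\|f\|_-\le\delta^{1/2}$ this map has norm at most $CD^2\delta$ and Lipschitz constant at most $CD^2\delta^{1/2}$. For large $J$ it is thus a contraction of the ball.

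At the fixed point, $v=u^0+w$ solves $L_0v=\mathbf 1_S\dv(\Gamma\nabla v)$ in $\T^2\times\R$, and
\begin{equation}\label{eq:final}
\|\Gamma\|_{C^J}+\|w\|_+\le D\|f\|_-\le\delta^{1/4}.
\end{equation}
The function $v$ is smooth, by elliptic regularity. Set
\[
u=\re v,\qquad A=\diag(B_0+\Gamma,1),\qquad A_\infty=\diag(B_0,1).
\]
Then $u$ solves \eqref{eq:main} for $|t|<J$. By \eqref{eq:final}, $A\to A_\infty$ in every $C^k$ as $J\to\infty$.

\smallskip
\textbf{Step 2. The doubling indices.} As $\Xi\cap(-\Xi)=\emptyset$, we have
\[
m(t):=\|u(\cdot,t)\|_{\T^2}^2=\tfrac12\|v(\cdot,t)\|_{\T^2}^2 .
\]
The equation gives
\[
m''=2\int_{\T^2}\big(|\partial_tu|^2+(B_0+\mathbf 1_S\Gamma)\nabla u\cdot\nabla u\big)\ge0.
\]
Being convex and integrable at $+\infty$, the function $m$ is nonincreasing. By \eqref{eq:err} and \eqref{eq:final}, its mean over $S_j$ is comparable to $W_j^2$. Therefore
\begin{equation}\label{eq:m}
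m(j)\ge cW_j^2,\qquad m(j+1)\le CW_j^2\qquad(|j|\le J).
\end{equation}

The function $t$ solves \eqref{eq:main} with constant flux $e_3$, so $\bar Ae_3=e_3$. Hence $E_\rho=\{x\cdot\bar B^{-1}x+t^2<\rho^2\}$ for a uniformly elliptic matrix $\bar B$.

Take $R=J-1$. For large $J$, the set $E_{\theta R}$ contains $[0,2\pi]^2\times[-J_0-1,-J_0]$. We have $n_j\le\frac32P$ for $j\le-J_0$. By \eqref{eq:m} and \eqref{eq:W},
\[
N_u(R)\le\log\big(CR^dW_{-J}/W_{-J_0}\big)\le C_2J^3 .
\]

Next fix $\rho_*$, independent of $J$, so large that $E_{\rho_*}$ contains $[0,2\pi]^2\times[-j_*-1,-j_*]$, where $j_*=\lceil\theta\rho_*\rceil+2$. On $E_{\theta\rho_*}$ we have $t\ge-j_*+2$. Hence, for large $J$,
\[
N_u(\rho_*)\ge\log\big(cW_{-j_*}/W_{-j_*+1}\big)\ge n_{-j_*+1}-C\ge2^{J_0}.
\]
Given a large $N$, we choose $J=\lfloor(N/C_2)^{1/3}\rfloor$. This proves the first two inequalities of the theorem.

\smallskip
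\textbf{Step 3. The nodal set.} Let $\frac1{32}\le t\le\frac1{16}$. Since $|k_1|\ge|k_0|$, \eqref{eq:phi} and \eqref{eq:pure} give
\[
W_1\le y_1(t)\le\delta W_0e^{-|k_1|t}\le2\delta y_0(t).
\]
With \eqref{eq:pointwise} and \eqref{eq:final}, this yields
\[
\big\|u(\cdot,t)/y_0(t)-\cos(k_0\cdot x)\big\|_{\T^2}\le C\delta^{1/4}.
\]
So, for at least half of the values of $x_2$, the same bound holds on the circle $\T\times\{x_2\}$, with a larger $C$.

This circle contains $2n_0$ arcs of length $2\pi/(3n_0)$ on which $|\cos(k_0\cdot x)|\ge\frac12$, with alternating signs. On all but $C\delta^{1/2}n_0$ of these arcs, $u$ has the sign of the cosine at some point. Thus $u$ has at least $n_0$ zeros on the circle.

Integrating the number of zeros over $(x_2,t)$ gives a lower bound for the Hausdorff measure. We conclude that
\[
\mathcal H^{d-1}\big(\{u=0\}\cap E_{\theta R}\big)\ge cn_0\ge c\,2^{J_0}\ge e^{cN^{1/3}}R^{d-1},
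\]
after decreasing $c$. \qed

\section{Further results and remarks}\label{sec:further}

\subsection{Non-periodic coefficients}

Section~\ref{sec:far} uses periodicity only through the bound $|\phi_j|+|\Psi_j|\le C\epsilon_0r/\tau^2$, on a region $\{r\ge r_0\}$ with $r_0\ge\tau$ and $\mathcal C\subset\{r\ge2r_0\}$. Let $A$ be any uniformly elliptic symmetric field that has correctors and flux correctors bounded by $C(1+|x|)^\alpha$, for some $0\le\alpha<1$. The same argument and Lemma~\ref{lem:doubling} then give
\[
N_u(R)\le N\quad\Longrightarrow\quad N_u(\rho)\le CN\ \text{ for }\ CN^{2/(1-\alpha)}\le\rho\le R .
\]
The minimal scale is thus polynomial in the doubling index.

\subsection{Some open questions}\label{sec:open}

Theorem~\ref{thm:doubling} is optimal, but a gap remains between Corollary~\ref{cor:lip} and Theorem~\ref{thm:example}. The exponent $1/3$ comes from the cost $K^{CJ}$ in Lemma~\ref{lem:moment}, which forces the starting frequency $P$ to be of order $J^2$.

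Our example starts at the scale $R\approx N^{1/3}$, already below the minimal scale of Theorem~\ref{thm:doubling}. We do not know whether the same growth can occur for solutions with $R\ge CN$. The field $A_N$ also depends on $N$. This is enough to test estimates whose constants depend on ellipticity and smoothness bounds, as those of \cite{LS,KZZ,AKS2} do, but it leaves open the behavior for one fixed field.

\appendix

\section{Periodic calculus and a result for the Laplacian}\label{app:periodic}

We write $\langle\cdot\rangle_Y$ for the mean over the cell. The corrector $\phi_j$ is the periodic solution with zero mean of $\dv A(e_j+\nabla\phi_j)=0$, and $\bar Ae_j=\langle A(e_j+\nabla\phi_j)\rangle_Y$.

By the De Giorgi--Nash theorem, $\phi_j$ is H\"older continuous with some exponent $\alpha$. Caccioppoli's inequality then gives $\int_{B_s(x)}|\nabla\phi_j|^2\le Cs^{d-2+2\alpha}$ for $s\le1$. The flux corrector $\Psi_j$ is obtained by convolving $A(e_j+\nabla\phi_j)-\bar Ae_j$ with periodic kernels of size $|x|^{1-d}$, so it is bounded; see \cite[Chapter 3]{She}.

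\begin{proof}[Proof of Lemma~\ref{lem:bloch}]
For small $\omega\in\mathbb C^d$, consider the form
\[
\mathfrak a_\omega(U,V)=\langle A(\nabla-i\omega)U\cdot(\nabla+i\omega)V\rangle_Y .
\]
By Poincar\'e's inequality, $\re\mathfrak a_\omega(U,\bar U)\ge c\|U\|_{H^1(Y)}^2$ for periodic $U$ with zero mean. So there is a unique periodic $\tilde b_\omega$ with mean $1$ such that $\mathfrak a_\omega(\tilde b_\omega,V)=0$ for all periodic $V$ with zero mean. It depends holomorphically on $\omega$.

With $\tilde p(\omega)=\mathfrak a_\omega(\tilde b_\omega,1)$, we have $\mathfrak a_\omega(\tilde b_\omega,V)=\tilde p(\omega)\langle V\rangle_Y$ for all periodic $V$. In other words,
\[
L(e^{-i\omega\cdot x}\tilde b_\omega)=\tilde p(\omega)e^{-i\omega\cdot x}.
\]
Expanding at $\omega=0$ gives $\tilde b_\omega=1-i\sum_j\omega_j\phi_j+O(|\omega|^2)$ in $H^1(Y)$. Since $\bar A=I$, it follows that $\tilde p(\omega)=\omega\cdot\omega+O(|\omega|^3)$. We now set
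\[
p(\omega)=h^{-2}\tilde p(h\omega),\qquad b_\omega(y)=\tilde b_{h\omega}(y/h).
\]
Then (a) holds, and (b) follows from Cauchy's estimates.

For (c), note that $b_\omega$, $\partial_{\omega_j}b_\omega$ and their gradients in $y$ are $h\mathcal L$-periodic, with mean squares bounded by $C$. Write $g=g_0+\dv G$, with $g_0,G$ compactly supported and $\|g_0\|+\|G\|\le C\|g\|_{H^{-1}}$. It then suffices to bound
\[
\Theta(\xi)=\int\psi(y)e^{-i\xi\cdot y}a_\xi(y)\,dy
\]
in $L^2(B_{2\kappa})$, where $\psi\in L^2$ has compact support and $a_\xi$ is $h\mathcal L$-periodic with bounded mean square. By the Cauchy--Schwarz inequality,
\[
|\Theta(\xi)|^2\le C|hY|\int_{hY}\Big|\sum_{z\in h\mathcal L}\psi(y+z)e^{-i\xi\cdot z}\Big|^2dy .
\]
For small $h$, the ball $B_{2\kappa}$ lies in a cell of the lattice dual to $h\mathcal L$, whose volume is $(2\pi)^d/|hY|$. Parseval's identity gives $\|\Theta\|_{B_{2\kappa}}\le C\|\psi\|$.
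\end{proof}

\begin{lem}\label{lem:laplace}
Let $\tau\in\Z+\frac{d+1}2$, $\tau\ge d+2$, and $r^\tau g\in L^2(\R^d)$. Then $-\Delta z=g$ has a solution in $\R^d\setminus\{0\}$ with
\[
\tau\|r^{\tau-2}z\|+\|r^{\tau-1}\nabla z\|+\tau^{-1}\|r^\tau\nabla^2z\|\le C\|r^\tau g\| .
\]
\end{lem}

\begin{proof}
Let $a=\tau-2+d/2\in\Z+\frac12$, and write $z=r^{-a}Z(\log r,x/r)$. On spherical harmonics of degree $n$, and with $\lambda$ the Fourier variable dual to $\log r$, the operator $Z\mapsto r^{a+2}\Delta z$ is multiplication by
\[
(i\lambda-a-n)(i\lambda-a+n+d-2).
\]
The first factor has modulus at least $c(|\lambda|+n+\tau)$. The second has modulus at least $\max\{\frac12,\,c(|\lambda|+n)-C\tau\}$, hence at least $c(|\lambda|+n+\tau)/\tau$. We can therefore solve the equation on $\R\times\mathbb S^{d-1}$ with
\[
\tau^2\|Z\|+\tau\|Z\|_{H^1}+\|Z\|_{H^2}\le C\tau\|r^\tau g\| .
\]
Returning to $z$ gives the result.
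\end{proof}

\section{The biorthogonal family: proof of Lemma~\ref{lem:moment}}\label{app:moment}

By symmetry, we may assume that the elements of $\mathcal K$ have second coordinate $\pm1$. For $k'\in\mathcal K$, write
\[
\xi'=k'+\eta,\qquad s_{k'}=|\xi'|-|k'|,\qquad \tilde s_{k'}=-|\xi'|-|k'| ,
\]
and let $\xi=k+\eta$. All these vectors lie in $\pm\Xi$, so their coordinates are nonzero integers.

\smallskip
\textbf{Step 1. Coincidences between exponents.} By the triangle inequality, $\tilde s_{k'}\le-|\eta|\le s_k$. Equality on the right would mean $\xi=ak$ with $0\le a<1$, which is impossible since $|\xi_2|\ge1=|k_2|$. Hence $s_k\ne\tilde s_{k'}$ for all $k'$.

Suppose that $s_{k'}=s_k$ with $k'\ne\pm k$, so that $|\xi|+|k'|=|\xi'|+|k|$. The square roots of distinct square-free integers are linearly independent over $\mathbb Q$ \cite{Bes}. Since $|k|^2$ and $|k'|^2$ have different square-free parts, we get $|\xi|=|k|$ and $|\xi'|=|k'|$. Thus $s_k=0$.

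The points $k'$ with $s_{k'}=0$ lie on the line $2\eta\cdot k'=-|\eta|^2$. This line is neither of the lines $k_2'=\pm1$, because $(0,\pm2)\notin3\Z^2$. It therefore contains at most two points of $\mathcal K$. In all cases, there is at most one $k'\ne k$ with $s_{k'}=s_k$.

\smallskip
\textbf{Step 2. Separating two equal exponents.} For such a $k'$, we claim that the linear forms $G\mapsto Gk\cdot\xi$ and $G\mapsto Gk'\cdot\xi'$ on symmetric matrices are not proportional. If they were, the unordered pairs of lines $\{\R k,\R\xi\}$ and $\{\R k',\R\xi'\}$ would coincide.

If $k'=-k$, this forces $\eta$ to be parallel to $k$, whereas $s_k=s_{-k}$ gives $\eta\cdot k=0$. This is impossible.

If $k'\ne-k$, then $k$ and $k'$ are not parallel, so $\xi=ak'$ and $\xi'=a'k$ for some $a,a'$. From $\eta=ak'-k=a'k-k'$ we get $a=-1$. Then $|k'|=|\xi|=|k|$, which is again impossible.

The two forms have integer coefficients of size at most $CK^2$. So there is an integer symmetric matrix $G$ with
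\[
|G|\le CK^2,\qquad |Gk\cdot\xi|\ge1,\qquad Gk'\cdot\xi'=0 .
\]
If there is no such $k'$, we impose only the first two conditions.

\smallskip
\textbf{Step 3. Separating distinct exponents.} Let $\Sigma=\{s_{k'},\tilde s_{k'}:k'\in\mathcal K\}\setminus\{s_k\}$. It has at most $4J+4$ elements, and all the exponents have modulus at most $4K$. For $s\in\Sigma$, the number $s_k-s$ is a signed sum of four square roots of integers. It is thus a nonzero algebraic integer of degree at most $16$, whose conjugates are bounded by $12K$. Consequently,
\[
|s_k-s|\ge(12K)^{-15}.
\]

Fix a nonnegative, nonzero Gevrey function $\psi_0\in C_c^\infty(0,1)$ with $|\psi_0^{(n)}|\le C^{n+1}n^{2n}$. Set $\psi(t)=\psi_0(Kt)$ and
\[
\Pi=\prod_{s\in\Sigma}(-\partial_t-s)\,\psi .
\]
For every real $s'$, integration by parts gives
\[
\int e^{s't}\,\Pi\,dt=\prod_{s\in\Sigma}(s'-s)\int e^{s't}\psi\,dt .
\]
This vanishes for $s'\in\Sigma$, and its modulus is at least $K^{-CJ}$ for $s'=s_k$. Since $J\le K$, we also have $\|\Pi\|_{C^J}\le K^{CJ}$. The function
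\[
\Gamma_{k,\eta}(t)=\Big((Gk\cdot\xi)\int e^{s_kt'}\Pi(t')\,dt'\Big)^{-1}\Pi(t)\,G
\]
therefore has all the required properties. \qed

\end{document}
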